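\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\enc}{\mathrm{enc}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\snd}{\mathrm{sec}}

\title{Optimal Metric Compression for Every Finite $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor depending only on $p$, how many bits it takes to store all distances among $n$ points of $\ell_p$ with distortion $1\pm\epsilon$, for every $1\le p<\infty$ and every $0<\epsilon\le1/2$. For distances in $[1,\Phi]$, $q=\max\{2,p\}$ and $\epsilon\ge n^{-1/q}$, the answer is $\Theta(\epsilon^{-q}n\log(2\epsilon^qn)+n\log\log\Phi)$. Indyk and Wagner proved this for $p\le2$ and $\epsilon\ge n^{-1/2+\Omega(1)}$. For Euclidean metrics we also find the dependence on the dimension.

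For $p>2$, constant $\epsilon$ and polynomial $\Phi$, this lowers the cost per point from $\exp(O((\log n)^{1-2/p}))$ bits to $O(\log n)$ bits. Thus these metrics compress as well as Euclidean metrics do, even though the Johnson--Lindenstrauss theorem is false for them.
\end{abstract}

\section{Introduction}
Many computations on a high-dimensional dataset look only at the distances between its points, and can tolerate a small relative error in them. For such computations the coordinates may be thrown away and replaced by any bit string from which the distances can be estimated. The length of the shortest such string measures how much information the geometry of the dataset holds.

Indyk and Wagner~\cite{IW17,IW22} found this length for Euclidean metrics, provided that the error is not too small and the dimension is large enough. Their sketch starts with Johnson--Lindenstrauss dimension reduction~\cite{JL84}, and it reaches $\ell_p$ for $p<2$ through an embedding into Euclidean space. Neither tool is available for $p>2$. This leaves a basic question: \emph{is logarithmic space per point special to $p\le2$, or does it suffice in every $\ell_p$ with finite $p$?} We show that it suffices. Our construction uses no dimension reduction theorem, and its size is optimal at every error level.

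\subsection{Problem definition}
We use the formulation of~\cite{IW22}.

\begin{definition}[metric sketching]
An instance of \emph{$\ell_p$-metric sketching} is a list of points $x_1,\ldots,x_n\in\R^d$ whose distances $r_{ij}=\norm{x_i-x_j}_p$, $i\ne j$, lie in $[1,\Phi]$. A solution with error $\epsilon$ has two parts:
\begin{itemize}
\item A \emph{sketching algorithm}, which turns the points into a bit string, the \emph{sketch}.
\item An \emph{estimation algorithm}, which is given the sketch and any $i\neq j$, and outputs a number in $[(1-\epsilon)r_{ij},(1+\epsilon)r_{ij}]$.
\end{itemize}
Both know the parameters. The \emph{optimal sketch size} is the least possible worst-case length of the sketch.
\end{definition}

Throughout, $0<\epsilon\le1/2$, $\Phi\ge10$, and logarithms are in base $2$. The exponent $p$ is fixed, implicit constants depend only on $p$, and $n$ is at least a constant depending on $p$.

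\paragraph{Euclidean metrics.}
The main theorem of~\cite{IW22} gives a sketch of $O(\epsilon^{-2}n\log n+n\log\log\Phi)$ bits for $p=2$, and consequently for $1\le p\le2$. The matching lower bound is proved there for $d=\Omega(\epsilon^{-2}\log n)$ and $\epsilon\ge n^{-1/2+\Omega(1)}$.

\paragraph{$\ell_p$-metrics with $p>2$.}
For arbitrary $p$, the same paper gives $O(n(d+\log n)\log(1/\epsilon)+n\log\log\Phi)$ bits, which is small only in low dimension. A recent preprint of OpenAI~\cite{OAI26} reduces the dimension to $\exp(C_{p,\epsilon}(\log n)^{1-2/p})$. The best earlier bound that we know of for constant $\epsilon$ comes from composing these two results. That route cannot lead to $O(\log n)$ bits per point, since Naor and Ren~\cite{NR26} showed that dimension $\Omega((\log n/(\log\log n)^2)^{p/2})$ may be needed for constant distortion.

\subsection{Our results}
Define
\[
F_q(n,\epsilon)=
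\begin{cases}
\epsilon^{-q}\log(2\epsilon^qn)&\text{if }\epsilon\ge n^{-1/q},\\[2pt]
n\log\big(2/(\epsilon^qn)\big)&\text{if }\epsilon<n^{-1/q}.
\end{cases}
\]

\begin{theorem}[$\ell_p$-metric compression]\label{thm:main}
Let $1\le p<\infty$ and $q=\max\{2,p\}$. The optimal sketch size for $\ell_p$-metrics of unrestricted dimension is
\[ \Theta\big(nF_q(n,\epsilon)+n\log\log\Phi\big). \]
The sketch is computed in expected polynomial time and is always correct. An estimate takes time $O(\epsilon^{-2}\log n\log\log n)$ if $p\le2$, and $\epsilon^{-p}(\log n)^{O(1)}$ if $p>2$.
\end{theorem}

In particular, for $p>2$ and $\epsilon\ge n^{-0.99/p}$ the size is $\Theta(\epsilon^{-p}n\log n+n\log\log\Phi)$. For $p\le2$, the theorem recovers the size bound of~\cite{IW22}, and improves its first term when $\epsilon\le n^{-1/2+o(1)}$. It cannot extend to $p=\infty$, where constant error already costs $\Omega(n^2)$ bits~\cite{IW22}.

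For Euclidean metrics we can also account for the dimension.

\begin{theorem}[Euclidean metric compression in every dimension]\label{thm:dim}
Let $2\le d\le n$, $\Phi\ge5n$ and $\Lambda=\log(2n/d)$. If $d\le\epsilon^{-2}\Lambda$, the optimal sketch size for $\ell_2$-metrics in dimension $d$ is
\[ \Theta\Big(nd\log\frac{2\Lambda}{\epsilon^2d}+n\log n+n\log\log\Phi\Big). \]
Otherwise it is $\Theta(nF_2(n,\epsilon)+n\log\log\Phi)$. The upper bounds do not need the assumption $\Phi\ge5n$.
\end{theorem}

Table~\ref{tbl} lists some special cases. Our Euclidean estimation time does not depend on $\Phi$, whereas that of~\cite{IW22} is $O(\epsilon^{-2}\log n\log(\epsilon^{-1}\Phi\log n))$. We do not match their almost linear sketching time, as we inspect all pairs. Also, the constant in our upper bound grows without limit as $p\to\infty$ and as $p$ decreases to $2$.

\subsection{Additional related work}
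\begin{table}\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}\toprule
Regime & Earlier upper bound & This paper\\\midrule
$2<p<\infty$, constant $\epsilon$ & $\exp(O((\log n)^{1-2/p}))$ \cite{OAI26,IW22} & $\Theta(\log n)$\\
$1\le p\le2$, $\epsilon=n^{-1/2}$ & $O(n\log n)$ \cite{IW22} & $\Theta(n)$\\
$p=2$, $d=\epsilon^{-2}=\sqrt n$ & $O(d\log n)$ \cite{IW22} & $\Theta(d\log\log n)$\\\bottomrule
\end{tabular}
\caption{Bits per point when $5n\le\Phi\le n^{O(1)}$.}\label{tbl}
\end{table}

\paragraph{Sketching with additive error.}
Alon and Klartag~\cite{AK17} studied the easier task of storing inner products of points in the Euclidean unit ball with additive error $\epsilon$. Together with Jain's sharp form of the Johnson--Lindenstrauss theorem~\cite{Jain26}, their work settles that task for all $d\le n$ and $\epsilon\ge2/\sqrt n$. Theorem~\ref{thm:dim} is the counterpart for relative error. Its new part is the upper bound. The lower bound is in essence known from~\cite{AK17,LN17,IW22}, and we include a short proof that covers our whole range of parameters.

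\paragraph{Sketching individual vectors.}
For $p>2$, data-oblivious sketches that estimate $\ell_p$ distances within a constant factor need $d^{\Omega(1)}$ bits~\cite{BJKS04}. Weaker guarantees avoid this barrier. Andoni, B{\l}asiok and Filtser~\cite{ABF23} estimate inner products of bounded vectors with additive error, and the exponent $\max\{2,p\}$ appears in their communication bounds. Bao et al.~\cite{BBM25} give short data-dependent sketches for $\ell_p$ with bounded \emph{average} distortion.

\paragraph{Distance oracles.}
For general metrics, Thorup and Zwick~\cite{TZ05} obtain distortion $2k-1$ with $O(kn^{1+1/k})$ words. Krauthgamer and Petruschka~\cite{KP25} obtain better tradeoffs of this kind in $\ell_p$, again for large distortion. We use the oracle of~\cite{TZ05}, and the sampling hierarchy behind the emulators of~\cite{TZ06} (see also~\cite{HP19}), to choose which vectors to store.

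\subsection{Technical overview}
As in~\cite{IW22}, we store approximate displacements between some pairs of points, and add them up to approximate $x_i-x_j$. The danger is that a short vector may be written as a sum of long ones, whose errors then swamp it.

We replace the tree of~\cite{IW22} by a graph with $O(n)$ arcs, divided into \emph{stages}. Every pair is joined by a walk with at most one arc from each stage $s$, and that arc is at most $3^s$ times longer than the distance of the pair. Stage $s$ has only $O(nb^{-s})$ arcs, where the constant $b$ is ours to choose. So we can store stage $s$ with precision exponentially small in $s$, as long as the cost of a vector is polynomial in the inverse precision. Both the errors and the costs then form geometric series.

\paragraph{$\ell_p$-metrics with $p>2$.}
It remains to store one vector at a cost independent of $d$. We use the max-stability of exponential variables, a standard tool in sketching~\cite{ST10,And17}. It provides a random diagonal matrix $D$ for which $\E\norm{Dz}_\infty$ is proportional to $\norm z_p$. In expectation, at most $\theta^{-p}$ coordinates of $Dx$ exceed $\theta\norm x_p$, and only these matter at precision $\theta$. Naming them would cost an extra logarithmic factor, so we hash the coordinates into about $\theta^{-p}$ buckets and keep one number per bucket. Hashing $Dx$ also appears in~\cite{And17}, with a number of buckets polynomial in $d$. Here each bucket keeps its largest entry in place of a sum, and the main work is to combine tables of different sizes along a walk.

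Averaging $\epsilon^{-2}$ such estimates at precision $\epsilon$ would cost $\epsilon^{-p-2}$ bits. The multilevel Monte Carlo method~\cite{Hei01,Gil08} brings this down to $\epsilon^{-p}$. Finally, we allow a few pairs to be estimated wrongly and list their corrections. This turns $\log n$ into $\log(2\epsilon^qn)$.

\subsection{Paper organization}
After the preliminaries in Section~\ref{sec:prelim}, we build the graph in Section~\ref{sec:spanner}. Section~\ref{sec:sketch} reduces metric sketching to the encoding of single vectors. Sections~\ref{sec:euc} and~\ref{sec:lp} supply the encodings for $p\le2$ and for $p>2$, which completes the upper bounds. The lower bounds are in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}
We write $\norm\cdot$ for $\norm\cdot_p$. The \emph{scale} of a vector $x\ne0$ is $\nu(x)=2^{\lceil\log\norm x\rceil}$, so $\norm x\le\nu(x)<2\norm x$. The scale of $x_i-x_j$ takes $O(\log\log\Phi)$ bits to store. Integers are written in a prefix-free code that spends $O(\log(2+|a|))$ bits on $a$. Running times count an operation on real numbers, or the reading of one stored integer, as one step.

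With $k=\epsilon^{-q}$ we have $F_q(n,\epsilon)=\min\{k,n\}\log(2\max\{k,n\}/\min\{k,n\})$. Hence $F_q(n,\epsilon)\ge\log n$, and multiplying $n$ or $\epsilon$ by a constant changes $F_q$ by at most a constant factor.

We need the following form of the Thorup--Zwick oracle. Its query algorithm finds the point $w$ by membership tests alone, without reading any distance.

\begin{theorem}[\cite{TZ05}]\label{thm:tz}
Given an $N$-point metric $(A,\mathrm d)$ and an integer $k\ge1$, one can compute in expected polynomial time a graph on $A$ with $O(kN^{1+1/k})$ edges, and tables holding $O(kN^{1+1/k})$ point names, with the following property. Given $u,v\in A$, the tables yield in time $O(k)$ a point $w$, equal or adjacent to each of $u$ and $v$, such that $\mathrm d(u,w)+\mathrm d(w,v)\le(2k-1)\mathrm d(u,v)$.
\end{theorem}

\subsection{Correcting estimates}
\begin{lemma}\label{lem:refine}
Let $r>0$, and suppose $|M-r|\le\min\{y\epsilon r,r/2\}$. Then there is an integer $a$ with $|a|\le2y+1$ and $|M(1+a\epsilon)-r|\le\epsilon r$.
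\end{lemma}
\begin{proof}
Take the integer nearest to $(r-M)/(\epsilon M)$, and use $r/2\le M\le3r/2$.
\end{proof}

\begin{lemma}\label{lem:repair}
Let $0<\beta\le1$. Suppose that a random sketch has expected length at most $S$, and that its estimates $M_{ij}$ satisfy
\begin{enumerate}
\item[(i)] $\Pr[|M_{ij}-r_{ij}|>y\epsilon r_{ij}]\le\beta^2/y$ for all $y\ge1$;
\item[(ii)] $\Pr[|M_{ij}-r_{ij}|>r_{ij}/2]\le1/(4n^2)$.
\end{enumerate}
Then an expected $O(1)$ trials produce a sketch of $O(S+\beta n^2+\log n)$ bits with error $\epsilon$ on all pairs. The estimation time grows by $O(\log n)$.
\end{lemma}
\begin{proof}
Put $Y_{ij}=|M_{ij}-r_{ij}|/(\epsilon r_{ij})$. Call a pair $i<j$ \emph{wrong} if $Y_{ij}>1$, and let $J$ be the number of wrong pairs. By (i), both $J$ and $\sum_{\text{wrong}}\log(2+Y_{ij})$ have expectation $O(\beta^2n^2)$. By Markov's inequality and (ii), with probability at least $1/2$ these two quantities and the sketch length are at most ten times their expectations, and no pair has error above $r_{ij}/2$. Repeat until this happens.

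List the wrong pairs in lexicographic order. For each, record the integer from Lemma~\ref{lem:refine} and the gap from the previous wrong pair. The integers take $O(\beta^2n^2)$ bits. The gaps sum to at most $n^2$, so by concavity they take $O(J\log(2+n^2/J))=O(n\sqrt J)=O(\beta n^2)$ bits. For every $\lceil\log n\rceil$-th entry, also store the pair itself and a pointer into the list, using $O(J+\log n)$ bits in all. A binary search and a short scan then locate any pair in time $O(\log n)$.
\end{proof}

\section{The graded spanner}\label{sec:spanner}
This section uses only the triangle inequality. Let $X=\{x_1,\ldots,x_n\}$. An \emph{arc} is an ordered pair $(u,v)$ of distinct points of $X$, and its \emph{displacement} is $u-v$.

\begin{lemma}\label{lem:spanner}
For every $b\ge2$, one can compute in expected polynomial time sets of arcs $G_0,\ldots,G_m$, with $m=O(\log\log n)$, such that:
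\begin{enumerate}
\item[(i)] $\sum_sb^s|G_s|=O(b^3n)$.
\item[(ii)] For all $i\ne j$ there is a walk from $x_i$ to $x_j$ that takes at most one arc from each $G_s$, and that arc has length at most $3^sr_{ij}$.
\item[(iii)] A structure of $O(b^3n\log n)$ bits returns this walk in time $O(\log n)$.
\end{enumerate}
\end{lemma}

We call $G_0,\ldots,G_m$ a \emph{graded spanner}, and $G_s$ its \emph{stage} $s$. An arc that belongs to several stages is treated as a separate arc in each. The rest of the section proves the lemma.

\subsection{Construction}
Let $\rho=1/(2b^2)$, $k=\lceil\log n\rceil$ and $\tau=\lceil\log(2k)\rceil$. Set $A_0=X$. For $t<\tau$, obtain $A_{t+1}$ by keeping each point of $A_t$ independently with probability $\rho$.

For $t<\tau$ we define an undirected edge set $E_t$ as in~\cite{TZ06}. For each $u\in A_t$, list $A_t$ by increasing distance from $u$, starting with $u$ and breaking ties by index. The first point of the list that belongs to $A_{t+1}$ is the \emph{pivot} $\pi_t(u)$. Join $u$ to all other points of the list up to and including the pivot, or to all of them if $A_{t+1}$ is empty. Let $E_\tau$ be the edge set given by Theorem~\ref{thm:tz} for $A_\tau$ and $k$.

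Finally, let each of $G_{2t}$ and $G_{2t+1}$ consist of both orientations of all edges in $E_t$. Thus $m=2\tau+1$.

\subsection{Size}
Given $A_t$, each point adds at most $1/\rho$ edges in expectation. So for $t<\tau$,
\[ b^{2t}\,\E|E_t|\le b^{2t}n\rho^{t-1}=2b^2n2^{-t}. \]
Since $n^{1/k}\le2$, we have $|E_\tau|=O(k|A_\tau|)$, and $b^{2\tau}k\,\E|A_\tau|=kn2^{-\tau}\le n$. By Markov's inequality, after an expected $O(1)$ attempts,
\[ \sum_{t<\tau}b^{2t}|E_t|+b^{2\tau}k|A_\tau|=O(b^2n). \]
This gives (i). We store the arcs and the pivots $\pi_t(u)\ne u$ in static dictionaries with constant lookup time, together with the tables of Theorem~\ref{thm:tz}. This gives the space bound in (iii).

\subsection{Routing}
Start with $(u_0,v_0)=(x_i,x_j)$. At step $t<\tau$, stop if $u_t=v_t$ or $\{u_t,v_t\}\in E_t$. Otherwise the pivot $u_{t+1}=\pi_t(u_t)$ exists and precedes $v_t$ in the list of $u_t$, so $\norm{u_t-u_{t+1}}\le\norm{u_t-v_t}$. The same holds for $v_{t+1}=\pi_t(v_t)$. By the triangle inequality and induction,
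\[ \norm{u_t-v_t}\le3^tr_{ij} \]
at every step reached. If step $\tau$ is reached, connect $u_\tau$ to $v_\tau$ through the point $w$ of Theorem~\ref{thm:tz}. This takes at most two edges, each of length at most $(2k-1)3^\tau r_{ij}\le6^\tau r_{ij}$.

The resulting walk $u_0,u_1,\ldots,v_1,v_0$ takes at most two edges from each $E_t$, of length at most $6^tr_{ij}\le3^{2t}r_{ij}$. Assign them to stages $2t$ and $2t+1$. The time spent is $O(\tau+k)$. This proves Lemma~\ref{lem:spanner}.\qed

\section{From vectors to metrics}\label{sec:sketch}
A \emph{chain} is a sequence of vectors $z_0,\ldots,z_m$ whose sum $z$ is nonzero and satisfies $\norm{z_s}\le3^s\norm z$ for all $s$. The displacements along the walk of Lemma~\ref{lem:spanner} form a chain with sum $x_i-x_j$, where $z_s=0$ if stage $s$ is unused. We now specify what we need from an encoding of these displacements.

\begin{definition}[probe]
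A \emph{probe of exponent $\kappa\geq1$} for $\ell_p$ consists, in each dimension, of a random seed $\omega$, strings $\enc_{s,\ell}(x,\omega)$ for all $x\ne0$ and integers $s,\ell\ge0$, and a decoder. We call $\ell$ the \emph{resolution}. For a chain $z_0,\ldots,z_m$ with sum $z$, the decoder receives $m$, $\ell$, and the triples $(s,\nu(z_s),\enc_{s,\ell}(z_s,\omega))$ with $z_s\ne0$. It does not receive $\omega$. It outputs a number $W_\ell$. For a constant $C\ge2$ depending only on $p$, we require:
\begin{enumerate}
\item[(P1)] The expected length of $\enc_{s,\ell}(x,\omega)$ is at most $C^{s+1}2^{\kappa\ell}$.
\item[(P2)] For every chain there is a random variable $W=W(\omega)$ such that
\[ \E W=\norm z,\qquad\E W^2\le C\norm z^2,\qquad\E(W_\ell-W)^2\le C4^{-\ell}\norm z^2\quad\text{for all }\ell. \]
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:reduction}
If $\ell_p$ has a probe of a constant exponent $\kappa\ne2$, then $\ell_p$-metrics have sketches of $O(nF_q(n,\epsilon)+n\log\log\Phi)$ bits, where $q=\max\{2,\kappa\}$.
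\end{theorem}

We prove this first for $\epsilon\ge n^{-1/q}$.

\subsection{The sketch and its size}
Build the graded spanner with $b=C$, and store the scale of every displacement. Let $L=\lceil\log(1/\epsilon)\rceil+L_0$ for a large integer constant $L_0$. Let $R$ be the least odd integer that is at least $4q\log(2\epsilon^qn)$, and put
\[ K_\ell=\big\lceil2^{(1+q/2)L-(1+\kappa/2)\ell}\big\rceil\qquad(0\le\ell\le L). \]
The exponent here is nonnegative. Since $\kappa\ne2$, we have $\sum_{\ell\le L}2^{(\kappa/2-1)\ell}=O(2^{(q/2-1)L})$. It follows that
\begin{equation}\label{eq:K}
\sum_{\ell\le L}K_\ell2^{\kappa\ell}=O(2^{qL}),\qquad\sum_{\ell\le L}\frac{4^{-\ell}}{K_\ell}=O(4^{-L}).
\end{equation}

The sketch has $R$ independent \emph{rounds}. In a round we draw $K_\ell$ independent seeds for each $\ell\le L$. For each of these seeds, we store the encodings of all displacements, with their stages as $s$, at resolution $\ell$ and, if $\ell\ge1$, also at resolution $\ell-1$.

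By (P1) and~\eqref{eq:K}, one round spends $O(C^s\epsilon^{-q})$ expected bits on an arc of stage $s$. By Lemma~\ref{lem:spanner}(i), all encodings together take $O(n\epsilon^{-q}R)=O(nF_q(n,\epsilon))$ expected bits. This is $O(n^2)$, so a pointer from each arc to its encodings adds $O(n\log n)$ expected bits in all. The spanner takes $O(n\log n)$ bits and the scales take $O(n\log\log\Phi)$ bits.

\subsection{Distance estimation}
Given $i\ne j$, find their walk, and write $r=r_{ij}$. Fix a round. Let $\Delta_\ell$ be the average of $W_\ell-W_{\ell-1}$ over the $K_\ell$ seeds drawn for $\ell$, where $W_{-1}=0$. The estimate of the round is $Z=\sum_{\ell\le L}\Delta_\ell$.

\begin{lemma}
If $L_0$ is large enough, then $\E(Z-r)^2\le(\epsilon r/4)^2$.
\end{lemma}
\begin{proof}
The expectations telescope to $\E Z=\E W_L$, so (P2) gives $(\E Z-r)^2\le C4^{-L}r^2$. It also gives $\E(W_\ell-W_{\ell-1})^2=O(4^{-\ell}r^2)$ for all $\ell\ge0$. By independence and~\eqref{eq:K}, the variance of $Z$ is $O(4^{-L}r^2)$.
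\end{proof}

Let $M$ be the median of the $R$ estimates, and let $y\ge1$. One round errs by more than $y\epsilon r$ with probability at most $(4y)^{-2}$. If $M$ does so, then so do at least half of the rounds. Hence
\begin{equation}\label{eq:median}
\Pr[|M-r|>y\epsilon r]\le2^R(4y)^{-R}=(2y)^{-R}.
\end{equation}
Thus condition (i) of Lemma~\ref{lem:repair} holds with $\beta=2^{-R/2}\le(2\epsilon^qn)^{-2}$. Condition (ii) follows from~\eqref{eq:median} with $y=1/(2\epsilon)$, because
\[ \epsilon^R\le\epsilon^{2q}2^{-R/2}\le1/(4n^2). \]
Since $\beta n^2\le n\epsilon^{-q}$, Lemma~\ref{lem:repair} proves Theorem~\ref{thm:reduction} for $\epsilon\ge n^{-1/q}$.

\subsection{Smaller errors}
If $\epsilon<\epsilon_0:=n^{-1/q}$, build the sketch with error $\epsilon_0$, which is at most $1/2$ since $n$ is large. It takes $O(n^2+n\log\log\Phi)$ bits. Add an array that holds, for every pair, the integer of Lemma~\ref{lem:refine} with $y=\epsilon_0/\epsilon$. The array takes $O(n^2\log(2\epsilon_0/\epsilon))=O(nF_q(n,\epsilon))$ bits. This completes the proof of Theorem~\ref{thm:reduction}.\qed

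\subsection{Running times}\label{sec:time}
Suppose that the decoder runs in time $T2^{\kappa\ell}$ on the chains of the spanner. By~\eqref{eq:K} and $R=O(\log n)$, an estimate takes time $O(T\epsilon^{-q}\log n)$. The encodings below are computable in time polynomial in $d$ and their length, so the expected sketching time is polynomial.

\section{Euclidean metrics}\label{sec:euc}
\subsection{Unrestricted dimension}
\begin{lemma}\label{lem:gauss}
$\ell_2$ has a probe of exponent $1$, whose decoder runs in time $O(m+1)$.
\end{lemma}
\begin{proof}
The seed is a standard Gaussian vector $g$. To encode $x$, round $\langle g,x\rangle$ to the nearest integer multiple of $2^{-\ell}6^{-s}\nu(x)$ and store the integer. Its expected absolute value is at most $2^\ell6^s+1$, so its expected length is $O(1+\ell+s)$. This gives (P1).

The decoder adds the rounded values, takes the absolute value, and multiplies by $\sqrt{\pi/2}$. Let $W=\sqrt{\pi/2}\,|\langle g,z\rangle|$, so that $\E W=\norm z$ and $\E W^2=\frac\pi2\norm z^2$. The rounding errors sum to at most $\sum_s2^{-\ell}6^{-s}3^s\norm z\le2^{1-\ell}\norm z$. This gives (P2).
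\end{proof}

With Theorem~\ref{thm:reduction} and Section~\ref{sec:time}, this proves the upper bounds of Theorem~\ref{thm:main} for $p=2$. The case $1\le p<2$ follows as in~\cite{IW22}. By Schoenberg's theorem~\cite{Sch38}, the numbers $r_{ij}^{p/2}$ are the distances of a Euclidean point set, which can be found by factoring its Gram matrix. Sketch that set with error $\epsilon/3$, and raise the estimates to the power $2/p$.

\subsection{Low dimension}
We now prove the upper bound of Theorem~\ref{thm:dim} for $d\le\epsilon^{-2}\Lambda$; the other case was just covered. We combine the graded spanner with the randomized rounding of~\cite{AK17}, in the two-copy form used in~\cite{IW22}.

Let $\delta^2=c\epsilon^2d/\Lambda$ for a small constant $c\le1$, and note that $\delta\le1$. Take the graded spanner with $b=2$. For a displacement $x$ of stage $s$, round each coordinate independently to one of the two neighboring multiples of $\delta6^{-s}\nu(x)/\sqrt d$, so as to preserve its expectation. Store $\nu(x)$ and two independent roundings. The stored integers have average absolute value at most $1+6^s/\delta$, so by concavity they take $O(d(s+\log(2/\delta)))$ bits. By Lemma~\ref{lem:spanner}, the total size is $O(nd\log(2/\delta)+n\log n+n\log\log\Phi)$.

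Let $z=x_i-x_j$ and $r=\norm z$. Summing along the walk gives independent vectors $Z',Z''$, each with mean $z$ and independent coordinates. Every coordinate deviates from its mean by at most
\[ \sum_s\delta6^{-s}\cdot2\cdot3^sr/\sqrt d\le4\delta r/\sqrt d. \]
In particular $\norm{Z'}\le5r$. We output $M=\sqrt{\max\{0,\langle Z',Z''\rangle\}}$. Then
\[ r|M-r|\le|M^2-r^2|\le|\langle Z'-z,z\rangle|+|\langle Z',Z''-z\rangle|. \]
Apply Hoeffding's inequality to both terms, conditioning on $Z'$ in the second. For small enough $c$ and all $y\ge1$, we get
\[ \Pr[|M-r|>y\epsilon r]\le4\exp\Big(-\frac{y^2\epsilon^2d}{3200\,\delta^2}\Big)\le2^{-16y^2\Lambda}. \]
This gives condition (i) of Lemma~\ref{lem:repair} with $\beta=d/n$. Taking $y=1/(2\epsilon)$ gives condition (ii), because $\Lambda/\epsilon^2\ge\max\{d,\Lambda\}\ge\frac12\log(2n)$. The corrections add $O(nd)$ bits, which proves the bound.

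\section{$\ell_p$-Metrics with $2<p<\infty$}\label{sec:lp}
\begin{theorem}\label{thm:probe}
For $2<p<\infty$, $\ell_p$ has a probe of exponent $p$, whose decoder runs in time $2^{p\ell}2^{O(m+1)}$.
\end{theorem}

The spanner has $m=O(\log\log n)$. So this theorem, with Theorem~\ref{thm:reduction} and Section~\ref{sec:time}, gives the remaining upper bounds of Theorem~\ref{thm:main}.

\subsection{Exponential scaling}
Let $\xi_1,\ldots,\xi_d$ be independent exponential variables of rate $1$, and define $(Dx)_k=\xi_k^{-1/p}x_k$. For $t>0$,
\begin{equation}\label{eq:tail}
\Pr[|(Dx)_k|>t]\le(|x_k|/t)^p.
\end{equation}
The variable $\norm{Dx}_\infty^{-p}=\min_k\xi_k/|x_k|^p$ is exponential with rate $\norm x^p$. Therefore
\begin{equation}\label{eq:moments}
\E\norm{Dx}_\infty=\Gamma(1-1/p)\norm x,\qquad\E\norm{Dx}_\infty^2=\Gamma(1-2/p)\norm x^2.
\end{equation}

\begin{lemma}\label{lem:count}
Let $z,\alpha,f\in\R^d$ with $\norm z=1$, and let $t>0$ and $j\ge1$. Consider the tuples $(k,k_1,\ldots,k_j)$ of distinct coordinates such that $|(D\alpha)_k|\ge\norm{Dz}_\infty$ and $|(Df)_{k_i}|>t$ for all $i$. Their expected number is at most $\norm\alpha^p(\norm f/t)^{pj}$.
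\end{lemma}
\begin{proof}
Fix a tuple, and let $A$ be the event $|(D\alpha)_k|\ge\norm{Dz}_\infty$. It is empty if $|\alpha_k|<|z_k|$. Otherwise it says that an exponential variable of rate $|\alpha_k|^p$ is at most an independent one of rate $1-|z_k|^p$, so
\[ \Pr[A]=\frac{|\alpha_k|^p}{|\alpha_k|^p+1-|z_k|^p}\le|\alpha_k|^p. \]
The other $j$ events are upper bounds on $\xi_{k_1},\ldots,\xi_{k_j}$. Conditioning on them keeps all variables independent, makes these $j$ variables stochastically smaller, and leaves the others, including $\xi_k$, unchanged. Decreasing $\xi_{k_i}$ can only increase $\norm{Dz}_\infty$, so the conditioning does not increase the probability of $A$. By~\eqref{eq:tail}, the tuple is counted with probability at most $|\alpha_k|^p\prod_i(|f_{k_i}|/t)^p$. Now sum over tuples.
\end{proof}

\subsection{Bucket tables}
The seed consists of $D$ and of independent uniform labels $h_1,\ldots,h_d\in[0,1)$. Fix a resolution $\ell$, and put
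\[ \theta=2^{-\ell},\qquad a=\lceil1+3p\log18\rceil,\qquad N_s=2^{\lceil p\ell\rceil+as}. \]
The \emph{$s$-buckets} are the $N_s$ dyadic subintervals of $[0,1)$ of length $1/N_s$. A bucket \emph{contains} coordinate $k$ if it contains $h_k$. The \emph{children} of an $s$-bucket are the $(s+1)$-buckets inside it.

For a finite list $y$ of reals, let $\tp(y)$ be an entry of largest absolute value, with its sign; ties go to the positive entry. Let $\snd(y)$ be the second largest absolute value, counted with multiplicity. Each is $0$ if the list is too short. For every index $k$ of the list,
\begin{equation}\label{eq:top}
|\tp(y)-y_k|\le2\max_{k'\ne k}|y_{k'}|,
\end{equation}
since either $\tp(y)=y_k$, or the maximum bounds both $|\tp(y)|$ and $|y_k|$. For $y\in\R^d$, the notation $\tp_B(y)$ and $\snd_B(y)$ refers to the coordinates contained in the bucket $B$.

\paragraph{Encoding.}
Let $\lambda=\theta18^{-s}\nu(x)$. For each $s$-bucket $B$ in order, round $\tp_B(Dx)$ to the nearest integer multiple of $\lambda$, and store the integer. This is $\enc_{s,\ell}(x,\omega)$.

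Bucket $B$ takes $O(1+|\{j\ge0:|\tp_B(Dx)|>2^j\lambda\}|)$ bits. By~\eqref{eq:tail}, the expected total is
\[ O\Big(N_s+\sum_{j\ge0}\big(\norm x/(2^j\lambda)\big)^p\Big)=O\big(2^{p\ell}(2^{as}+18^{ps})\big). \]
This proves (P1).

\paragraph{Decoding.}
For an $s$-bucket $B$, let $T_s[B]$ be the rounded value of $\tp_B(Dz_s)$, which is $0$ if $z_s=0$. Starting from $V_{m+1}=0$, compute for $s=m,\ldots,0$ and every $s$-bucket $B$
\[ V_s[B]=T_s[B]+\tp\big(V_{s+1}[B']:B'\text{ is a child of }B\big). \]
This order lets large entries from late stages cancel before their buckets are merged. Let $\widetilde U=\max_B|V_0[B]|$, and output $W_\ell=\widetilde U/\Gamma(1-1/p)$. The time is $O(\sum_{s\le m}N_s)$, as claimed.

\subsection{Error analysis}
Fix a chain with sum $z$. Let $U=\norm{Dz}_\infty$ and $W=U/\Gamma(1-1/p)$. By~\eqref{eq:moments}, (P2) will follow from
\begin{equation}\label{eq:goal}
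\E(\widetilde U-U)^2=O(\theta^2\norm z^2).
\end{equation}
The only property of the scales that we use below is $\nu(z_s)\le2\norm{z_s}$, so we may choose units in which $\norm z=1$. Then
\begin{equation}\label{eq:round}
|T_s[B]-\tp_B(Dz_s)|\le\theta6^{-s}.
\end{equation}

Let $w_s=z_s+\cdots+z_m$ and $w_{m+1}=0$. Since $w_s=z-\sum_{s'<s}z_{s'}$, we have $\norm{w_s}\le3^s$. With absolute values taken coordinatewise, put
\[ f_s=16\cdot6^s\big(|z_s|+|w_{s+1}|\big),\qquad\text{so that}\qquad\norm{f_s}\le64\cdot18^s. \]
For a $0$-bucket $B$, define its \emph{largest collision} by
\[ \chi(B)=\max\big\{\snd_{B'}(Df_s):0\le s\le m,\ B'\subseteq B\text{ is an $s$-bucket}\big\}. \]

\begin{lemma}\label{lem:bucket}
For every seed and every $0$-bucket $B$, $\ |V_0[B]-\tp_B(Dz)|\le2\theta+\chi(B)$.
\end{lemma}
\begin{proof}
For an $s$-bucket $B$, let
\[ e_s(B)=|V_s[B]-\tp_B(Dw_s)|,\qquad\sigma_s(B)=\snd_B\big(D(|z_s|+|w_{s+1}|)\big). \]
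Note that $e_{m+1}=0$. Fix $s\le m$ and $B$. Write $\sigma=\sigma_s(B)$, and let $e$ be the maximum of $e_{s+1}$ over the children of $B$. We claim that
\begin{equation}\label{eq:rec}
e_s(B)\le\theta6^{-s}+8\sigma+3e.
\end{equation}
If $B$ contains no coordinate, then $e_s(B)=0$. Otherwise let $k$ be a coordinate in $B$ at which $D(|z_s|+|w_{s+1}|)$ is largest. At the other coordinates in $B$, each of $Dz_s$, $Dw_{s+1}$ and $Dw_s$ has absolute value at most $\sigma$. By~\eqref{eq:top} and~\eqref{eq:round},
\[ |T_s[B]-(Dz_s)_k|\le\theta6^{-s}+2\sigma,\qquad|\tp_B(Dw_s)-(Dw_s)_k|\le2\sigma. \]
Likewise, the child $B^*$ that contains $k$ satisfies $|V_{s+1}[B^*]-(Dw_{s+1})_k|\le2\sigma+e$. Every other child $B'$ satisfies $|V_{s+1}[B']|\le\sigma+e$. Applying~\eqref{eq:top} to the list of children gives
\[ \big|\tp\big(V_{s+1}[B']:B'\text{ is a child of }B\big)-(Dw_{s+1})_k\big|\le4\sigma+3e. \]
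Since $w_s=z_s+w_{s+1}$, the three displayed bounds add up to~\eqref{eq:rec}.

For a $0$-bucket $B$, iterating~\eqref{eq:rec} yields
\[ e_0(B)\le\sum_{s\le m}3^s\Big(\theta6^{-s}+8\max_{B'\subseteq B}\sigma_s(B')\Big)\le\sum_{s\le m}2^{-s}\Big(\theta+\frac{\chi(B)}2\Big)\le2\theta+\chi(B). \]
As $w_0=z$, this is the lemma.
\end{proof}

Some buckets may have collisions much larger than $\theta$. The next lemma shows that they rarely affect the maximum.

\begin{lemma}\label{lem:maxerr}
For every $t\ge\theta$, $\ \Pr[|\widetilde U-U|>2\theta+t]=O((\theta/t)^p)$.
\end{lemma}
\begin{proof}
Suppose that $|\widetilde U-U|>2\theta+t$. We first find a $0$-bucket $B$ with
\begin{equation}\label{eq:witness}
\chi(B)>t\qquad\text{and}\qquad|\tp_B(Dz)|+\chi(B)\ge U.
\end{equation}
If $\widetilde U<U$, take a bucket with $|\tp_B(Dz)|=U$. Then $|V_0[B]|<U-2\theta-t$, so Lemma~\ref{lem:bucket} gives $\chi(B)>t$. If $\widetilde U>U$, take a bucket with $|V_0[B]|=\widetilde U$. Then Lemma~\ref{lem:bucket} gives $|\tp_B(Dz)|+\chi(B)>U+t$, which implies~\eqref{eq:witness} because $|\tp_B(Dz)|\le U$.

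Let $\alpha_s=2(|z|+f_s)$. Call a coordinate $k$ \emph{$s$-large} if $(Df_s)_k>t$, and \emph{$s$-heavy} if $(D\alpha_s)_k\ge U$. By the definition of $\chi(B)$, for some $s$ there is an $s$-bucket inside $B$ with two distinct coordinates $k',k''$ at which $Df_s$ is at least $\chi(B)$. Both are $s$-large. Moreover, $B$ contains an $s$-heavy coordinate $k$. Indeed, if $\chi(B)\ge U/2$ we can take $k=k'$, and otherwise~\eqref{eq:witness} gives $|\tp_B(Dz)|\ge U/2$. According to whether $k\in\{k',k''\}$, one of the following has happened:
\begin{enumerate}
\item[(a)] An $s$-heavy coordinate shares its $s$-bucket with a different, $s$-large coordinate.
\item[(b)] Two $s$-large coordinates share an $s$-bucket, and a third, $s$-heavy coordinate lies in their $0$-bucket.
\end{enumerate}

Being large or heavy depends only on $D$, while the buckets depend only on the labels. A given pair is placed as in (a) with probability $1/N_s$, and a given triple as in (b) with probability $1/(N_0N_s)$. Both $\norm{\alpha_s}^p$ and $\norm{f_s}^p$ are at most $H_s=(130\cdot18^s)^p$. By Lemma~\ref{lem:count}, the probability that (a) or (b) happens for some $s$ is at most
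\[ \sum_{s\le m}\Big(\frac{H_s^2}{N_st^p}+\frac{H_s^3}{N_0N_st^{2p}}\Big)\le\frac{2}{t^p}\sum_{s\le m}\frac{H_s^3}{N_s}=O\big((\theta/t)^p\big). \]
Here we used $N_0t^p\ge1$ and $N_s\ge\theta^{-p}2^s18^{3ps}$.
\end{proof}

Since $p>2$, we have $\int_\theta^\infty t(\theta/t)^p\,dt=\theta^2/(p-2)$. So Lemma~\ref{lem:maxerr} implies~\eqref{eq:goal}, and Theorem~\ref{thm:probe} is proved.\qed

\section{Lower bounds}\label{sec:lower}
We finish the proofs of Theorems~\ref{thm:main} and~\ref{thm:dim} by counting, following the approach of~\cite{IW17,LN17,AK17}. If two instances share a sketch, their corresponding distances differ by a factor of at most $(1+\epsilon)/(1-\epsilon)\le\min\{3,1+4\epsilon\}$. It is enough to prove each term of a lower bound separately. In this section $e_0,e_1,\ldots$ are standard basis vectors.

\begin{lemma}\label{lem:easy}
$\Omega(n\log n+n\log\log\Phi)$ bits are necessary in $\ell_p$. If $\Phi\ge5n$, they are necessary already on the line.
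\end{lemma}
\begin{proof}
Choose a maximum matching of $[n]$. Place its $t$-th pair at $4e_t$ and $4e_t+e_0$, or on the line at $5t$ and $5t+1$. An unmatched point is placed as the first point of one more pair. Matched points are at distance $1$ and all other distances are at least $4$. So the $2^{\Omega(n\log n)}$ matchings need different sketches.

This proves the lemma unless $\log\Phi\ge n^2$. In that case, place $x_1$ at $0$ and the other points at distinct powers of $4$ in $[1,\Phi]$. The sketch determines the powers, and there are at least $(\log_4\Phi-n)^{n-1}=2^{\Omega(n\log\log\Phi)}$ choices.
\end{proof}

\begin{theorem}[$\ell_p$-metrics]
In unrestricted dimension, $\Omega(nF_q(n,\epsilon))$ bits are necessary, where $q=\max\{2,p\}$.
\end{theorem}
\begin{proof}
Finite Euclidean metrics embed isometrically into $\ell_p$, so we may assume $p\ge2$. Let $N=\lfloor(n-1)/2\rfloor$. Take the points $0,e_1,\ldots,e_N$ and $y_i=a_i+e_{N+i}$ for $1\le i\le n-1-N$, where $a_i\in[0,1]^N$ is supported on coordinates $1,\ldots,N$ and $\norm{a_i}\le1$. All distances lie in $[1,4]$, and
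\[ \norm{y_i-e_j}^p-\norm{y_i}^p=(1-a_{ij})^p-a_{ij}^p\qquad(1\le j\le N). \]
The derivative of $(1-a)^p-a^p$ on $[0,1]$ is at most $-p2^{2-p}$. Hence, for a constant $C$, two such instances with the same sketch satisfy $|a_{ij}-a'_{ij}|<\delta:=C\epsilon$ for all $i,j$. If all $a_{ij}$ are multiples of $\delta$, the sketch determines them.

Let $k=\lfloor\delta^{-p}\rfloor$. If $k=0$, then $F_p(n,\epsilon)=O(\log n)$ and Lemma~\ref{lem:easy} suffices. Otherwise $k=\Theta(\epsilon^{-p})$, and we count the choices for one vector $a_i$, using $(1+\lfloor x\rfloor)^2\ge2x$ for $x\ge1$.
\begin{itemize}
\item If $k\le N$, take $k$ disjoint blocks of $\lfloor N/k\rfloor$ coordinates, and put $\delta$ in at most one coordinate of each. This gives at least $(2N/k)^{k/2}$ choices.
\item If $k>N$, let each coordinate be any of $0,\delta,\ldots,\lfloor(k/N)^{1/p}\rfloor\delta$. This gives at least $(2k/N)^{N/(2p)}$ choices.
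\end{itemize}
In both cases $\norm{a_i}^p\le k\delta^p\le1$, and the number of choices is $2^{\Omega(F_p(n,\epsilon))}$. At least $N$ vectors are chosen independently of each other.
\end{proof}

With Lemma~\ref{lem:easy}, this completes the proof of Theorem~\ref{thm:main}. For a prescribed dimension we use a volume argument.

\begin{lemma}\label{lem:blocks}
There is a constant $0<c_0<1$ with the following property. Let $\Phi\ge3n$, and let $h,J\ge1$ be integers with $hJ\le d-1$ and $J2^h\le n/2$. Then $\ell_2$-metric sketching in dimension $d$ needs at least $\frac12nhJ\log\big(c_0/(\epsilon\sqrt J)\big)-1$ bits.
\end{lemma}
\begin{proof}
Split the first $hJ$ coordinates into $J$ blocks of size $h$. Take the $J2^h$ unit vectors $v$ that have entries $\pm1/\sqrt h$ on one block and vanish elsewhere. The remaining points, at least $n/2$ of them, are $y_i=(a_i,i/n)\in\R^{hJ+1}$, with arbitrary $a_i\in[0,(hJ)^{-1/2}]^{hJ}$. All distances lie in $[1/n,3]$, so scaling by $n$ gives a valid instance.

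We have $\norm{y_i+v}^2-\norm{y_i-v}^2=4\langle a_i,v\rangle$. So two instances with the same sketch satisfy $|\langle a_i-a_i',v\rangle|\le C\epsilon$ for all $i$ and $v$, with $C$ a constant. That is, every block of $a_i-a_i'$ lies in the $\ell_1$ ball of radius $C\epsilon\sqrt h$ in $\R^h$. This ball has volume $(2C\epsilon\sqrt h)^h/h!\le(6C\epsilon/\sqrt h)^h$, while a block of $a_i$ ranges over a cube of volume $(hJ)^{-h/2}$. If $6C\epsilon\sqrt J\le1$, at least $(6C\epsilon\sqrt J)^{-hJn/2}$ different sketches are therefore needed. Otherwise the claim is vacuous for $c_0\le1/(6C)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:dim}]
Lemma~\ref{lem:easy} supplies the terms $n\log n$ and $n\log\log\Phi$. Let $c_1=c_0^2/8$, and suppose first that $d\le\epsilon^{-2}\Lambda$.

If $c_1d\ge\lceil\Lambda\rceil$, take $h=\lceil\Lambda\rceil$ and $J=\lfloor c_1d/h\rfloor$. Then
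\[ \frac{c_1d}2\le hJ\le d-1,\qquad J2^h\le4c_1n\le\frac n2,\qquad\frac{c_0^2}{\epsilon^2J}\ge\frac{8\Lambda}{\epsilon^2d}, \]
and Lemma~\ref{lem:blocks} gives the first term of the bound.

If $c_1d<\lceil\Lambda\rceil$, then $d=O(\log n)$. Take $J=1$ and $h=\min\{d-1,\lfloor\log(n/2)\rfloor\}=\Omega(d)$. Lemma~\ref{lem:blocks} gives $\Omega(nd\log(1/\epsilon))-O(n\log n)$ bits. Together with Lemma~\ref{lem:easy} this gives $\Omega(nd\log(1/\epsilon)+n\log n)$, which suffices because $d\log\frac{2\Lambda}{\epsilon^2d}\le2d\log(1/\epsilon)+2\Lambda$.

Now suppose that $d>\epsilon^{-2}\Lambda$. Then $k=\epsilon^{-2}$ satisfies $4\le k<n$. Let $d'$ be the largest integer with $d'\le k\log(2n/d')$, so that $4\le d'<d$. The case already proved gives a lower bound of $\Omega(nd')$ in dimension $d'$, and hence in dimension $d$. By maximality, $x=(d'+1)/k$ satisfies $2x\ge x+\log x>\log(2n/k)$. Thus $d'=\Omega(F_2(n,\epsilon))$.
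\end{proof}

\end{document}
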